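\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\bP{\mathbf P}
\newcommand\bE{\mathbf E}
\newcommand\cN{\mathcal N}
\newcommand\cG{\mathcal G}
\newcommand\cD{\mathcal D}
\newcommand\cT{\mathcal T}
\newcommand\cK{\mathcal K}
\newcommand\e{\mathrm e}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}

\begin{document}

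\title[Ballistic propagation on the random XXZ chain]{Ballistic propagation of information on the weakly disordered XXZ quantum spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the nearest neighbor XXZ spin-$\frac12$ chain in a random field has a delocalized phase. For anisotropy slightly below the Heisenberg point and weak disorder, spin transport in the ground state is ballistic and information propagates with positive velocity, uniformly in the length of the chain. The light cone is sublinear at strong disorder, so the chain undergoes a dynamical phase transition.
\end{abstract}

\keywords{Many-body localization, random XXZ spin chain, delocalization, Lieb--Robinson velocity, height functions}

\maketitle
\tableofcontents

\section{Introduction}

The XXZ chain in a random field is the standard model for the competition between disorder and interaction. It is expected to exhibit many-body localization (MBL) at strong disorder and to be delocalized at weak disorder (see \cite{Hu} for a mathematical introduction). Delocalization would have to be produced by the interaction, since the noninteracting XX chain is localized by arbitrarily weak disorder \cite{KP,SW}.

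The rigorous results known to us concern the localized side. Elgart and Klein proved that, in the Ising phase and in a parameter region depending on $E$, information spreads only within a logarithmic light cone in the energy window $[0,E]$. They did so first in finite volume \cite{EK22,EK23} and then in infinite volume \cite{EK26}. At all energies, Imbrie \cite{Im} derived MBL for a related chain from an unproved assumption on level spacings. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} proved that transport is anomalously slow at strong disorder. None of these results decides whether the chain has a phase transition, a possibility explicitly left open in \cite{EK23}.

A delocalized regime was predicted by Giamarchi and Schulz \cite{GS} and by Doty and Fisher \cite{DF}. On the basis of a renormalization group calculation, they found that the ground state of the easy-plane ferromagnetic chain remains superfluid in a weak random field when the anisotropy satisfies $\frac12<\Delta<1$. Superfluidity of a disordered one-dimensional Bose gas has been proved in a Gross--Pitaevskii limit \cite{KMSY}. We are not aware of a proof of delocalization for the random XXZ chain at any fixed nonzero disorder.

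In this article we give such a proof. Consider on $[1,L]\cap\Z$ the Hamiltonian
\begin{equation}\label{H}
H=\tfrac14\sum_{i=1}^{L-1}\left(\Delta(I-\sigma^z_i\sigma^z_{i+1})-\sigma^x_i\sigma^x_{i+1}-\sigma^y_i\sigma^y_{i+1}\right)+\lambda\sum_{i=1}^L\omega_i\cN_i,
\end{equation}
where $\cN_i=\frac12(I-\sigma_i^z)$. Up to a rescaling of the energy and of $\lambda$, this is the chain of \cite{EK23} with free boundary conditions. The following is an informal version of Theorems~\ref{thm:transport} and~\ref{thm:cone} and Proposition~\ref{prop:strong}.

\begin{theorem*}[Ballistic propagation, informal]
Let $\Delta<1$ be sufficiently close to $1$, and let the $\omega_i\in[0,1]$ be independent with a common, sufficiently regular density. If $0<\lambda\le\frac12(1-\Delta)^{3/2}$, then spin transport in the ground state is ballistic, and there is $v>0$ such that
\begin{equation}\label{informal}
\sup_{0\le s\le t}\ \max_{\abs{x-y}\ge vt}\E\norm{[\e^{isH}\cN_x\e^{-isH},\cN_y]}\ge c\,t^{-2}
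\end{equation}
for all large $t$ and all $L\ge Ct$. If $\lambda$ is large, then \eqref{informal} fails for every $v>0$.
\end{theorem*}

Thus, at weak disorder, no Lieb--Robinson bound \cite{LR} with velocity less than $v$ can hold, even after averaging over the disorder and allowing prefactors polynomial in time and volume. Local integrals of motion with exponential tails produce a logarithmic light cone \cite{NR}, so they are excluded too. The estimate of \cite{EK23} fails in this regime even in an arbitrarily small energy window above the ground state (Corollary~\ref{cor:window}). Since \eqref{informal} is unchanged by $H\to-H$, it also holds with the antiferromagnetic sign of the coupling that is customary in the MBL literature.

The new result is the weak disorder statement. The strong disorder statement is a short consequence of \cite{DGHP}, included to exhibit the transition. We do not prove MBL at strong disorder, thermalization at weak disorder, or uniqueness of the critical point. Our range of $\Delta$ is a small part of the predicted one, and does not include the Ising phase $\Delta>1$.

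The proof has three steps.
\begin{enumerate}
\item In imaginary time, the chain is a small perturbation of the random stirring process \cite{To}. We select a sparse network of world lines and condition on everything else. What remains is exactly an integer-valued height function on a planar lattice, with wide binomial weights and some frozen bonds. Energy estimates show that the frozen bonds are sparse.
\item We prove that every such height function is delocalized. This is a theorem of Kosterlitz--Thouless type. Earlier theorems of this kind use the expansion of Fr\"ohlich and Spencer \cite{FS,OS}, or symmetry and correlation inequalities \cite{La,AHPS,DEG}. Our weights have bounded support and arbitrary offsets, and our defects are dependent, so we give a different, probabilistic multiscale argument. It combines Mermin--Wagner shifts in the form used by Pfister \cite{Pf} with a decomposition into isolated islands in the style of G\'acs \cite{Ga}.
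\item Delocalization of the heights gives a positive Drude weight. A bound on the averaged compressibility, obtained by shifting the random field as in \cite{AW}, turns this into a positive velocity.
\end{enumerate}

Section~\ref{sec:model} states the results, and Section~\ref{sec:ingr} collects the ingredients of the proof. The delocalization theorem is proved in Section~\ref{sec:deloc} and applied to the chain in Section~\ref{sec:embed}. The weak disorder results are proved in Section~\ref{sec:main}, and the strong disorder bound in Section~\ref{sec:strong}.

The letters $C,c$ denote positive constants that may change from line to line. They never depend on $L$. In Sections~\ref{sec:ingr}--\ref{sec:embed} they do not depend on $\Delta$ or on the field either.

\section{The model and the main results}\label{sec:model}

\subsection{Model description}
Let $\La=[1,L]\cap\Z$ and $\Delta=1-\eps$ with $\eps>0$. Set $S_x=\frac12\sigma^z_x$, and let $X_{x,y}$ exchange the spins at $x$ and $y$. Up to an additive constant, \eqref{H} is
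\begin{equation}\label{H2}
H=\sum_{x=1}^{L-1}h_x+\sum_{x=1}^La_xS_x,\qquad h_x=\tfrac12(I-X_{x,x+1})+\eps S_xS_{x+1},
\end{equation}
with $a_x=-\lambda\omega_x$. A down spin is called a particle. We set
\[
\tau_t(O)=\e^{itH}O\e^{-itH},\qquad Q_x=\sum_{y\le x}\cN_y .
\]

The particle number is conserved. By the Perron--Frobenius theorem, each particle number sector has a unique lowest state, which is positive in the canonical basis. We write $E_0$ for the ground state energy and $\scal{\cdot}$ for the normalized trace over the ground state space. It is an average of such positive states, so in the proofs we may take it to be given by a single nonnegative unit vector $\psi$.

The density response function and its maximal average at distance $r$ are
\[
\chi_{xy}(t)=i\scal{[\tau_t(\cN_x),\cN_y]},\qquad \cK(r,t)=\max_{\abs{x-y}=r}\E\abs{\chi_{xy}(t)},
\]
where $\E$ is the expectation over $\omega$. Transport is ballistic if the second moment of the response grows linearly in $t$. (For comparison, it stays bounded for diffusion.)

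\subsection{Ballistic propagation}
The first theorem needs no assumption on the law of the field. In particular, it holds for each individual small field.

\begin{theorem}[Ballistic transport]\label{thm:transport}
There exists $\eps_0>0$ such that for each $\eps\in(0,\eps_0)$ there are $c,C>0$ with the following property. If $\abs{\lambda\omega_x}\le\eps^{3/2}$ for all $x$, $L\ge C$, and $0<t\le L/C$, then
\begin{equation}\label{transport}
\int_0^t\sum_{r\ge1}r^2\,\cK(r,s)\,ds\ge c\,t^2 .
\end{equation}
\end{theorem}

Let $d(u)=\min\{u,1-u\}$. We call a probability density $\varrho$ on $(0,1)$ \emph{regular} if it is positive and $C^2$, with $\abs{(\ln\varrho)''}\le Cd^{-2}$ and $\int\varrho\, d^{-2}<\infty$. An example is $\varrho(u)=30u^2(1-u)^2$.

\begin{theorem}[Linear light cone]\label{thm:cone}
Let $\eps\in(0,\eps_0)$ and $0<\lambda\le\frac12\eps^{3/2}$, and let the $\omega_x$ be independent with a common regular density. Then there are $v,c,C>0$ such that \eqref{informal} holds for all $t\ge C$ and $L\ge Ct$.
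\end{theorem}

Let $P_E$ be the spectral projection of $H$ onto $[E_0,E_0+E]$. The next statement is the negation of slow propagation as formulated in \cite{EK23}. The approximants constructed there satisfy the norm bound below, as noted in \cite{EK26}.

\begin{corollary}[No logarithmic light cone in any energy window]\label{cor:window}
Let $\eps\in(0,\eps_0)$, $\sup_x\abs{\lambda\omega_x}\le\eps^{3/2}$, and $E>0$. There is no constant $C$ such that for all $L,x,t,r$ one can find a random observable $O_t$, supported within distance $r$ of $x$, with $\norm{O_t}\le C(L+\abs t)^C$ and
\begin{equation}\label{EKbound}
\E\norm{P_E(\tau_t(\cN_x)-O_t)P_E}\le C(L+\abs t)^C\e^{-r/C}.
\end{equation}
\end{corollary}

\subsection{The transition}

\begin{proposition}[Strong disorder]\label{prop:strong}
Let $\eps\in(0,1)$, and let the $\omega_x$ be independent with a common regular density. For all sufficiently large $\lambda$ there is $C_\lambda$ such that for all $L$, $t$ and $x\ne y$,
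\[
\E\norm{[\tau_t(\cN_x),\cN_y]}\le C_\lambda(1+\abs t)\abs{x-y}^{-8}.
\]
\end{proposition}

In this case the left side of \eqref{informal} is $O(t^{-7})$ for every $v>0$, and the left side of \eqref{transport} is $O(t^{11/8})$. Hence, for fixed $\Delta\in(1-\eps_0,1)$, both conclusions hold for small $\lambda$ and fail for large $\lambda$.

\section{Key proof ingredients}\label{sec:ingr}

In this section and in Section~\ref{sec:embed}, $\eps$ is small and $H$ is given by \eqref{H2}, with fixed fields satisfying $\abs{a_x}\le\eps^{3/2}$.

\subsection{Energy estimates}
For an interval $J$ we set
\[
h_J=\sum_{\{x,x+1\}\subset J}h_x,\qquad M_J=\frac1{\abs J}\sum_{x\in J}S_x .
\]

\begin{lemma}\label{lem:block}
If $\abs J\le(24\eps)^{-1/2}$, then $h_J\ge\eps\abs JM_J^2-2\eps$. Consequently, every interval $J$ satisfies $h_J\ge-C\eps(1+\eps^{1/2}\abs J)$.
\end{lemma}

\begin{proof}
Let $J=[1,n]$, where we may assume $n\ge2$. In this proof expectations are taken in an arbitrary unit vector $\phi$, and $D=\sum_{x<n}\scal{I-X_{x,x+1}}$. The exchange $X_{x,y}$ is a product of neighboring exchanges in which each occurs at most twice. The triangle and Cauchy--Schwarz inequalities therefore give
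\begin{equation}\label{moving}
\scal{I-X_{x,y}}\le4nD .
\end{equation}

With indices taken modulo $n$, let $W_d=\sum_xS_xS_{x+d}$. The average of $W_1,\dots,W_{n-1}$ is
\[
\overline W=\frac{n^2M_J^2-n/4}{n-1}\ge nM_J^2-\tfrac12 .
\]
Telescoping, and using $\sum_z(S_z-S_{z+1})=0$, we get
\[
W_1-\overline W=\sum_z(S_z-S_{z+1})G_z,\qquad G_z=\sum_{d=1}^{n-2}\frac{n-1-d}{n-1}\,(S_{z-d}-M_J).
\]
Here $G_z=\sum_x\alpha_xS_x$ with $\abs{\alpha_x}\le1$, $\sum_x\alpha_x=0$, and $\alpha_z=\alpha_{z+1}$. Adding to $G_z^2$ the corresponding squares for the other two spin components, and using \eqref{moving}, we find
\[
\scal{G_z^2}\le\tfrac12\sum_x\alpha_x^2-\tfrac12\sum_{x\ne y}\alpha_x\alpha_y\scal{I-X_{x,y}}\le\tfrac n2+2n^3D .
\]
The exchange $X_{z,z+1}$ commutes with $G_z$ and anticommutes with $S_z-S_{z+1}$. Hence
\[
\abs{\scal{(S_z-S_{z+1})G_z}}\le\sqrt2\scal{I-X_{z,z+1}}^{1/2}\norm{G_z\phi}.
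\]
Summing over $z$, with \eqref{moving} for the pair $(n,1)$, gives $\abs{\scal{W_1-\overline W}}\le3n\sqrt D+6n^2D$. Therefore
\[
\scal{h_J}\ge\tfrac12D+\eps\left(n\scal{M_J^2}-\tfrac34-3n\sqrt D-6n^2D\right)\ge\eps n\scal{M_J^2}-2\eps
\]
when $\eps n^2\le\frac1{24}$. For a general interval, cut it into short blocks and use $h_x\ge-\eps/4$ between the blocks.
\end{proof}

The next lemma says that removing the couplings in a few intervals costs little energy. The error is proportional to the number of intervals and does not involve the volume.

\begin{lemma}\label{lem:remove}
Let $w=\lceil\eps^{-3/4}\rceil$. If $I_1,\dots,I_p\subset\La$ are disjoint intervals of length at most $w$, then
\[
H-\sum_{i=1}^ph_{I_i}\ge E_0-Cp\,\eps^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $E(J)$ be the lowest eigenvalue of $h_J+\sum_{x\in J}a_xS_x$, and let $|+\rangle$ be the normalized sum of the two basis vectors of $\mathbb C^2$. We claim that there is a state on $J$, of energy at most $E(J)+C\eps^{3/4}$, whose last spin is $|+\rangle$.

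If $\abs J\le w$, take all spins equal to $|+\rangle$. This state has energy $0$, and $E(J)\ge-C\eps^{3/4}$ by Lemma~\ref{lem:block}.

Otherwise let $J=[1,n]$, and let $\phi\ge0$ be its ground state. Put $\theta_x=\frac\pi{2w}(x-n+w)_+$, and let $\zeta_x\in\{0,1\}$ be independent with means $\cos^2\theta_x$. Sample a spin configuration from $\phi^2$. Write its entries, in order, on the sites with $\zeta_x=1$, discarding any that are left over. Put independent uniform spins on the other sites. Our trial state is the square root of the law of the result. Its last spin is $|+\rangle$, since $\zeta_n=0$.

The expectation of $X_{x,x+1}$ in this state is the Hellinger affinity between the law and its image under the exchange. The affinity can only decrease if $\zeta$ is included in the configuration and exchanged along with the spins. Distinguishing the four values of $(\zeta_x,\zeta_{x+1})$, we obtain that the expectation of $h_x$ is at most
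\[
\tfrac12\sin^2(\theta_{x+1}-\theta_x)+\sum_jp_{x,j}\scal{\phi,h_j\phi},
\]
where $p_{x,j}$ is the probability that the entries $j,j+1$ are written on the sites $x,x+1$.

Let $p_j=\sum_xp_{x,j}$. Then $p_j=1$ for $j<n-w$. Moreover $p_j$ is nonincreasing in $j$, because the position of the $j$-th entry increases with $j$ and $\cos^2\theta_x$ decreases with $x$. Thus $\sum_j(1-p_j)h_j$ is a convex combination of operators $h_{[j,n]}$ with $j\ge n-w$. By Lemma~\ref{lem:block} it is at least $-C\eps^{3/4}$. The field energy changes by at most $w\eps^{3/2}$, and the sines contribute at most $C/w$. This proves the claim.

The same holds for the first spin, and $h_x$ has expectation zero in $|+\rangle\otimes|+\rangle$. Hence
\[
E(J\cup J')\le E(J)+E(J')+C\eps^{3/4}
\]
for adjacent intervals $J,J'$. Since $E(I_i)\le0$, it follows that $E_0\le\sum_JE(J)+Cp\,\eps^{3/4}$, where $J$ runs over the components of $\La\setminus\bigcup_iI_i$. On the other hand, bounding the fields in the $I_i$ and the at most $2p$ connecting bonds trivially, we have $H-\sum_ih_{I_i}\ge\sum_JE(J)-Cp\,\eps^{3/4}$.
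\end{proof}

\subsection{The stirring representation}
In the \emph{free stirring process} each bond rings at rate one. At each ring a fair coin decides whether the contents of its two sites are exchanged. The trajectories of the contents are called \emph{strands}. Each strand carries a \emph{color}, particle or hole, and $\xi_t$ denotes the coloring of $\La$ at time $t$.

The generator of $\xi_t$ is $\frac12\sum_x(X_{x,x+1}-I)$. The rest of $H$ is a function $V=\sum_xV_x$ of the coloring, where $V_x$ depends on the sites $x,x+1$ and $\abs{V_x}\le\eps$. Let $\bP$ be the stationary law of the colorings, rings and coins whose restriction to each time interval $[s,t]$ has density
\begin{equation}\label{density}
\e^{(t-s)E_0}\,\psi(\xi_s)\exp\Big(-\int_s^tV(\xi_u)\,du\Big)\psi(\xi_t).
\end{equation}
The reference measure is counting measure for $\xi_s$ times the free law of the rings and coins.

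For real diagonal operators $F,G$, let $\Sigma_{F,G}$ be the real measure $\scal{F\psi,\mathbf 1(H-E_0\in d\nu)G\psi}$, and write $\Sigma_F=\Sigma_{F,F}$. By the Feynman--Kac formula,
\begin{equation}\label{FK}
\bE\,(F(\xi_t)-F(\xi_0))^2=2\int(1-\e^{-t\nu})\,d\Sigma_F(\nu),\qquad t\ge0.
\end{equation}

We work on an integer length scale $\ell$ with $\ell\,\eps^{7/20}\to1$ as $\eps\to0$. Thus
\begin{equation}\label{scales}
\eps^{3/4}\ell^2\to0,\qquad\eps\ell^2\to0,\qquad\eps\ell^3\to\infty .
\end{equation}

\begin{lemma}[Peierls estimates]\label{lem:peierls}
Fix $C_1$. Consider space-time boxes $I_i\times\cT_i$, $i=1,\dots,p$, with $\abs{I_i}\le C_1\ell$ and $\abs{\cT_i}\le C_1\ell^2$. Assume that any two of the time intervals are equal or disjoint, and that $I_i\cap I_j=\emptyset$ if $i\ne j$ and $\cT_i=\cT_j$. For $\eps$ small, depending only on $C_1$, the following hold.
\begin{enumerate}[label=(\roman*)]
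\item Let $\mathcal A_i$ be an event determined by the initial coloring of the $i$-th box, the rings and coins inside it, and independent auxiliary variables attached to it. Suppose that under free stirring $\mathcal A_i$ has probability at most $\delta$ for every initial coloring. Then $\bP(\bigcap_i\mathcal A_i)\le(2\delta^{1/4})^p$.
\item For $\kappa>0$,
\[
\bP\Big(\int_{\cT_i}\abs{I_i}M_{I_i}^2\,dt\ge\kappa\ell^3\text{ for all }i\Big)\le\big(2\e^{-\kappa\eps\ell^3}\big)^p .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We bound the operator norm of the transfer matrix of each time interval and multiply these bounds. It thus suffices to treat boxes with a common time interval, of length $\theta$. Put $H'=H-\sum_ih_{I_i}$. By Lemma~\ref{lem:remove} and \eqref{scales}, all errors of size $Cp\,\eps^{3/4}$ in the energy cost at most a factor $2^p$ over this time.

(i) Let $K(\xi,\xi')$ be the free expectation, starting from $\xi$, of $\mathbf 1_{\cap\mathcal A_i}\,\e^{-\int V}\mathbf 1\{\xi_\theta=\xi'\}$. Let $V_{\rm in}$ be the sum of the terms $\eps S_xS_{x+1}$ inside the $I_i$. By Cauchy--Schwarz, $K\le\sqrt{K_1K_2}$ entrywise. Here $K_1$ is defined like $K$ with $V-V_{\rm in}$ in place of $V$, and $K_2=\e^{-\theta(H+V_{\rm in})}$. A second application of Cauchy--Schwarz gives $\norm K\le\norm{K_1}^{1/2}\norm{K_2}^{1/2}$, as in \cite{Ki}.

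Lemma~\ref{lem:block}, with $2\eps$ in place of $\eps$, gives
\[
H+V_{\rm in}\ge H'-4p\eps\ge E_0-Cp\,\eps^{3/4}.
\]
To bound $K_1$, condition on the rings, coins and auxiliary variables in the boxes. We obtain a diagonal projection $\mathbf 1_{\cap\mathcal A_i}$ times a product of exchanges and operators $\e^{-sH'}$ with total time $\theta$. For every unit vector $\phi$, the average of $\norm{\mathbf 1_{\cap\mathcal A_i}\phi}$ over the conditioning is at most $\delta^{p/2}$. Hence
\[
\norm{K_1}\le\delta^{p/2}\e^{-\theta(E_0-Cp\eps^{3/4})},
\]
and so $\e^{\theta E_0}\norm K\le(2\delta^{1/4})^p$.

(ii) Lemmas~\ref{lem:block} and~\ref{lem:remove} give
\[
H-\eps\sum_i\abs{I_i}M_{I_i}^2\ge E_0-Cp\,\eps^{3/4}.
\]
By the Feynman--Kac formula, the expectation of $\exp(\eps\sum_i\int\abs{I_i}M_{I_i}^2)$ is at most $2^p$. Now apply Markov's inequality.
\end{proof}

\subsection{Binomial height fields}
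Make $\Z^2$ a triangular lattice by joining $x$ to $x+(1,0)$, $x+(0,1)$ and $x+(1,-1)$. Write $\nabla_e$ for the increment along a bond $e$, and $B(x,r)$ for a closed Euclidean ball.

\begin{definition}
A \emph{binomial height field} is a random function $Z:\Z^2\to\Z$, together with a $\sigma$-algebra $\cG_0$ and a finite box $\cD$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item There is a $\cG_0$-measurable set of \emph{frozen} bonds, which includes all bonds with an end outside $\cD$. The values of $Z$ outside $\cD$, and of $\nabla_eZ$ on frozen bonds, are $\cG_0$-measurable.
\item There are $\cG_0$-measurable integers $n_e,c_e$ such that, given $\cG_0$, the law of $Z$ on the configurations with these values is proportional to
\[
\prod_{e\text{ not frozen}}\binom{n_e}{k_e},\qquad k_e=c_e+\nabla_eZ .
\]
\end{enumerate}
A bond is \emph{$A$-defective} if it is frozen or if $\abs{k_e-n_e/2}>A\sqrt{n_e}$.
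\end{definition}

\begin{theorem}[Delocalization]\label{thm:deloc}
There is $\delta_0>0$ such that for each $A\ge1$ there is $n_0$ with the following property. Let $Z$ be a binomial height field with $n_e\ge n_0$ on all bonds that are not frozen. Let $R\ge100$, and assume
\begin{equation}\label{sparse}
\bP(\text{all bonds in }\mathcal S\text{ are $A$-defective})\le\delta_0^{\abs{\mathcal S}}
\end{equation}
for every set $\mathcal S$ of bonds in $B(0,4R)$. Let $\alpha_\pm$ be probability measures on $B(0,R)\cap\Z^2$ whose supports are at distance at least $R/10$. Then $\Xi=\sum_x(\alpha_+(x)-\alpha_-(x))Z(x)$ has variance at least $1$.
\end{theorem}

\section{Proof of the delocalization theorem}\label{sec:deloc}

We first replace $Z$ by a real-valued field whose law remembers the integers only at a sparse set of sites, called pins. We then remove the pins scale by scale. Once a region is free of pins, the field can be shifted in it at small cost.

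The constants are chosen in the order $\delta_0$, $A$, $\Gamma$, $n_0$, where $\Gamma$ is a large number introduced below. We set $\eta=10^{-14}$.

\subsection{Passing to real heights}
Let $s(y)=(A+2-\abs y)_+$. Fix a $C^2$ function $\chi:\R\to[0,1]$ which equals $1$ for $\abs y\le A+1$, is positive exactly where $s(y)>0$, and equals $s(y)^4$ near $\abs y=A+2$. Put
\[
u(y)=(1-\delta_0)\e^{-2y^2}\chi(y).
\]
Then $\abs{(\ln u)''}\le C_As^{-2}$ wherever $u>0$.

Let $\varphi=Z+U$, with the $U(x)$ independent and uniform on $[0,1)$. For a bond that is not frozen, set
\[
y_e=\frac{c_e+\nabla_e\varphi-n_e/2}{\sqrt{n_e}},\qquad s_e=s(y_e).
\]
Given $\varphi$ and $\cG_0$, \emph{accept} these bonds independently, with probabilities
\[
u(y_e)\binom{n_e}{\lfloor n_e/2\rfloor}\Big/\binom{n_e}{k_e}.
\]
By Stirling's formula, for $n_0$ large this probability is at most $\chi(y_e)$, and it is at least $1-2\delta_0$ if $e$ is not defective. Let $\zeta_e=s_e^{-2}$ on accepted bonds and $\zeta_e=0$ on all others. Given $\varphi$ and $\cG_0$, the $\zeta_e$ are independent, and their first two moments are bounded by $C_A$.

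Freeze all rejected bonds, and call the bonds that are not frozen \emph{free}. We shall modify $\varphi$ and reveal information about it in steps. A \emph{state} of this procedure consists of a $\sigma$-algebra $\cG$, a field $\varphi$, and $\cG$-measurable collections of frozen bonds, of sites called \emph{pins}, and of balls called \emph{holes}. It must satisfy the following conditions.
\begin{enumerate}[label=(S\arabic*)]
\item Let $G$ be the group of real functions which vanish outside $\cD$, have zero increment on frozen bonds, and are integers at the pins. Given $\cG$, the field $\varphi$ lies in a coset of $G$. Its density with respect to Haar measure is proportional to $\prod_{e\text{ free}}u(y_e)$.
\item Every frozen bond lies in a hole or joins two pins. All sites outside $\cD$ are pins.
\item On free bonds, $\nabla_e\varphi$ has its initial value. At each site, $\abs{\varphi-Z}$ is at most one plus the number of holes covering that site.
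\end{enumerate}

In the initial state there are no holes, and the pins are the ends of the frozen bonds. We reveal $\cG_0$, the set of accepted bonds, and the class of $\varphi$ modulo $G$. To check (S1), note that an accepted bond contributes a constant times $u(y_e)$ to the density of $\varphi$. The factor contributed by any other bond is unchanged when the same integer is added at both of its ends.

\subsection{Removing pins}

\begin{lemma}\label{lem:flat}
Consider a state, and a $\cG$-measurable $v\in G$ with $\abs{\nabla v}\le100/r$. Let
\[
D(t)=\sum_{e\text{ free}}\ln\frac{u(y_e+t\nabla_ev/\sqrt{n_e})}{u(y_e)} .
\]
If $n_0$ is large, depending on $A$ and $\Gamma$, then
\[
\bP\Big(\sum_{e:\,\nabla_ev\ne0}s_e^{-2}\le64\Gamma r^2\ \text{ and }\sup_{\abs t\le1/(4\eta)}\abs{D(t)}>\frac\eta2\ \Big|\ \cG\Big)\le\frac\eta2 .
\]
\end{lemma}

\begin{proof}
Fix an integer $K\ge1/\eta$ with $2\e^{-\eta^2K/2}\le\eta/2$. Suppose the bound on the sum holds. Then $s_e\ge1/(8\sqrt\Gamma r)$ for every bond in the sum. For $n_0$ large and $\abs t\le K$, the shift therefore changes each $s_e$ by at most a factor $2$, and
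\[
\abs{D''(t)}\le C_A\Gamma/n_0\le\eta^2/K .
\]

If moreover $D'(0)\ge\eta^2$, then $D(K)\ge\eta^2K/2$. Translation by $Kv$ preserves Haar measure and multiplies the density by $\e^{D(K)}$. So this case has conditional probability at most $\e^{-\eta^2K/2}$. The case $D'(0)\le-\eta^2$ is the same. In the remaining case $\abs{D'}\le2\eta^2$ on $[-K,K]$, which gives the required bound on $D$.
\end{proof}

We now describe an \emph{attempt} to remove the pins in a ball $B=B(x,3r)\subset\cD$. We assume that $x$ is a pin and that no site adjacent to $B$ is a pin. We also assume given a $\cG$-measurable $v\in G$ such that:
\begin{itemize}
\item $0\le v\le1$ and $\abs{\nabla v}\le100/r$;
\item $v=1$ at the pins in $B$;
\item $v=0$ at both ends of every bond not contained in $B$.
\end{itemize}
Choose $x_0\in B$ with $v(x_0)=0$, and put $t=\varphi(x)-\varphi(x_0)$. Reveal $\lfloor t\rfloor$, and the restriction of $\varphi-tv$ to $B$ modulo constants. Set $\varphi'=\varphi-\{t\}v$, where $\{t\}$ is the fractional part of $t$.

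Let $G'$ be the group obtained by freezing all bonds in $B$ and deleting the pins in $B$. Let $G_1$ consist of the $g\in G$ whose restriction to $B$ is a linear combination of $1$ and $v$. The homomorphism
\[
g\mapsto g-(g(x)-g(x_0))\,v
\]
maps $G_1$ onto $G'$ with kernel $\Z v$. Indeed, if $g'\in G'$ equals $a$ on $B$, then $g'+\theta v\in G_1$ exactly when $a+\theta\in\Z$. Since $\lfloor t\rfloor$ is known, $\varphi\mapsto\varphi'$ is a bijection from the configurations compatible with the revealed data onto a coset of $G'$, and it carries Haar measure to Haar measure. The density of $\varphi'$ is proportional to
\[
\mathsf a(\{t\})\prod_{e\text{ free},\ e\not\subset B}u(y_e),
\]
where $\mathsf a(\theta)$ is the product of the weights $u$ over the free bonds in $B$, evaluated on the field $\varphi'+\theta v$. The function $\mathsf a$ is determined by the revealed data.

Now toss a coin with success probability $\min_{[0,1]}\mathsf a/\mathsf a(\{t\})$, and reveal its outcome.
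\begin{itemize}
\item On \emph{success}, the factor $\mathsf a(\{t\})$ cancels. Replace $\varphi$ by $\varphi'$, freeze the bonds in $B$, delete the pins in $B$, and declare $B$ a hole.
\item On \emph{failure}, keep $\varphi$ and reveal it on $B$ modulo integer constants. Freeze the bonds in $B$, and make every site of $B$ a pin.
\end{itemize}
In both cases we obtain a new state.

Call the attempt \emph{regular} if the sum of $s_e^{-2}$ over the free bonds in $B$ is at most $64\Gamma r^2$. By Lemma~\ref{lem:flat},
\begin{equation}\label{fail}
\bP(\text{the attempt is regular and fails}\mid\cG)\le\eta .
\end{equation}
This event is measurable in the new state, because a failure reveals the increments in $B$.

\subsection{The multiscale procedure}
Define
\[
j_k=k+10,\quad b_k=100^{j_k},\quad L_0=1,\quad L_{k+1}=b_kL_k,\quad\rho_k=30\cdot10^{j_k}L_k .
\]
At the start of stage $k=0,1,\dots$, call a pin \emph{isolated} if there is no pin at a distance in $(10L_k,L_{k+1}]$ from it. Choose, by a fixed rule, a maximal set of isolated pins at mutual distances greater than $L_{k+1}$, and call them \emph{centers}. Every isolated pin is within $10L_k$ of a center. The complement of $\cD$ is an unbounded connected set of pins, so it is at distance greater than $L_{k+1}$ from every center.

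At each center $x$ we make attempts with $r=10^{i+1}L_k$, for $i=1,\dots,j_k$, stopping at the first success. All balls used have radius at most $\rho_k$. It remains to specify $v$, which has to be constant on the earlier holes.

For $j<k$ define $\Pi_j:\R^2\to\R^2$ as follows. It is the identity outside the disjoint balls of radius $L_{j+1}/2$ around the centers of the holes made at stage $j$. In each such ball it is the radial map
\[
\varsigma\mapsto\frac{(\varsigma-2\rho_j)_+}{1-4\rho_j/L_{j+1}}
\]
of the distance $\varsigma$ to the center. It moves points by at most $2\rho_j$, and its Lipschitz constant is $(1-120\cdot10^{-j_j})^{-1}$. Since $\sum_{i<j}2\rho_i\le L_j\le\rho_j$, the composition
\begin{equation}\label{Pi}
\Pi=\Pi_{k-1}\circ\dots\circ\Pi_0
\end{equation}
is constant on each hole made before stage $k$. It is $2$-Lipschitz and moves points by at most $L_k$. We take
\[
v(y)=\min\big\{1,\ (2-\abs{\Pi(y)-x}/r)_+\big\}.
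\]
This function equals $1$ on $B(x,r-L_k)$ and vanishes outside $B(x,2r+L_k)$. The first ball contains the pins near $x$, including those created by previous failures at $x$. All other pins, and all other holes of stage $k$, are at distance greater than $L_{k+1}-\rho_k$ from $x$. By (S2) we have $v\in G$, and all conditions for an attempt are met.

\subsection{The density of pins}
Tile $\Z^2$ by squares of side $L_k$, called $k$-boxes. Fix a site $z$ in each $k$-box, and call the box \emph{irregular} if
\[
\sum_{e\subset B(z,r)}\zeta_e>\Gamma r^2\quad\text{for some }r=2^iL_k\le L_{k+1}/2,\ i\ge0 .
\]
For $\Gamma$ large, Chebyshev's inequality bounds the probability of this event, given the initial field and $\cG_0$, by $\kappa_k^2$, where $\kappa_k=C_A/(\Gamma L_k)$. By (S3), if a $k$-box is not irregular, then every attempt of stage $k$ with center in it is regular.

We use four kinds of elementary events, each with a weight:
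\begin{enumerate}
\item a given bond is defective (weight $\delta_0^{1/2}$);
\item a given bond is not defective and is rejected (weight $(2\delta_0)^{1/2}$);
\item a given $k$-box is irregular (weight $\kappa_k$);
\item the $i$-th attempt of stage $k$ with center in a given $k$-box is made, is regular, and fails (weight $\eta^{1/2}$).
\end{enumerate}
A \emph{witness} for a $0$-box is an event of kind (1) or (2) for a bond at that site. A witness for a $(k+1)$-box is one of the following, where all $k$-boxes mentioned are within distance $L_{k+1}$ of it:
\begin{enumerate}[label=(\alph*)]
\item the union of witnesses for two $k$-boxes at distance at least $7L_k$ from each other;
\item a witness for a $k$-box, together with the $j_k$ events of kind (4) for that box;
\item the event that a $k$-box is irregular.
\end{enumerate}

If a $k$-box contains a pin at the start of stage $k$, then all events in one of its witnesses occur. This follows by induction. A pin present after stage $k$ was either not isolated, which gives (a), or lies within $\rho_k$ of a center at which all attempts failed, which gives (b) or (c).

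Also by induction, a witness for a $k$-box involves only bonds and boxes within distance $3L_k$ of it. Its events of kinds (1)--(3) involve disjoint sets of bonds. Suppose that these bonds lie in $B(0,4R)$. By \eqref{sparse} and the conditional independence of the acceptances, the probability that all its events of kinds (1)--(3) occur is at most the product of their squared weights. Applying \eqref{fail} successively gives the same bound for its events of kind (4). Taking the geometric mean of the two bounds, the probability of the witness is at most the product of all its weights.

Let $q_k$ be the sum of these products over the witnesses for a $k$-box. At most $16b_k^2$ $k$-boxes are available in (a)--(c). Hence $q_0\le15\delta_0^{1/2}$ and
\[
q_{k+1}\le(16b_k^2q_k)^2+16b_k^2\big(10^{-7j_k}q_k+\kappa_k\big).
\]
Choose $\delta_0$ so that $q_0\le b_0^{-10}$. Since $b_k^{12}/L_k$ is bounded, we can choose $\Gamma$ so that $16b_k^2\kappa_k\le\frac13b_{k+1}^{-10}$ for all $k$. If $q_k\le b_k^{-10}$, each of the other two terms is also at most $\frac13b_{k+1}^{-10}$. Therefore
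\begin{equation}\label{qk}
q_k\le b_k^{-10}\quad\text{for all }k.
\end{equation}

\subsection{Conclusion}
Choose $k$ with $L_k\le R/100<L_{k+1}$, and stop at the start of stage $k$. By \eqref{qk}, the probability that $B(0,3R)$ contains a pin is at most $(602b_k)^2q_k<0.01$. The expected number of holes covering a given site of $B(0,R)$ is at most $\sum_j16b_j^2q_j\le1$. Let $\Phi$ be defined like $\Xi$, with $\varphi$ in place of $Z$. By (S3), $\bE\abs{\Phi-\Xi}\le4$.

Let $f$ be a $25/R$-Lipschitz function which equals $1$ within distance $R/100$ of the support of $\alpha_+$, and vanishes at distance $R/20$ or more from it. Put $v=f\circ\Pi$, with $\Pi$ as in \eqref{Pi}. If $B(0,3R)$ contains no pin, then $v\in G$ and $\abs{\nabla v}\le100/R$. Translating $\varphi$ by $v$ increases $\Phi$ by $1$.

For $\Gamma$ large, Markov's inequality gives $\sum_{e\subset B(0,3R)}\zeta_e\le64\Gamma R^2$ with probability at least $0.99$. By Lemma~\ref{lem:flat}, there is thus an event $\mathcal F$ of probability at least $0.97$ on which $v\in G$ and $\abs{D(t)}\le\eta/2$ for $\abs t\le10^4$.

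Fix $a\in\R$. The translates of $\mathcal F\cap\{\abs{\Phi-a}\le45\}$ by $100jv$, for $j=0,\dots,99$, are disjoint. Each has at least half the probability of the original set, so that set has probability at most $0.02$. Consequently
\[
\bP(\abs{\Xi-a}\le5)\le0.02+0.03+\bP(\abs{\Phi-\Xi}>40)\le0.15 .
\]
Since $a$ is arbitrary, Theorem~\ref{thm:deloc} follows. \qed

\section{The height field of the spin chain}\label{sec:embed}

In this section we prove the following proposition.

\begin{proposition}\label{prop:fluct}
There is $\eps_0>0$ such that for each $\eps\in(0,\eps_0)$ there are $\ell$ and $T$ with the following property. Let $\abs{a_x}\le\eps^{3/2}$, $m\ge40$ and $L\ge70m\ell$. Translate $\La$ so that it contains $[-30m\ell,30m\ell]$, and set
\[
F=\frac1m\sum_{i=1}^mQ_{(2i-1)\ell}.
\]
Then $\bE\,(F(\xi_{2mT})-F(\xi_0))^2\ge1$.
\end{proposition}

We take $\ell$ as in \eqref{scales} and $T=\vartheta\ell^2$. The construction uses parameters $\delta,n_0,\vartheta,p_1,p_2$, which are fixed in Section~\ref{sec:defects} and do not depend on $\eps$.

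\subsection{A network of strands}
Cut space-time into a brick wall of \emph{cells}
\[
\big((i-1)\ell,(i+1)\ell\big]\times[jT,(j+1)T],\qquad i+j\text{ even}.
\]
Each \emph{segment} $(i\ell,(i+1)\ell]\times\{jT\}$ is half of the top of one cell and half of the bottom of another. The vertical sides of the cells are indexed by the pairs $(i,j)$ with $i+j$ odd. To such a side we attach the height
\[
Z(i,j)=Q_{i\ell}(\xi_{jT}).
\]
Join the two sides at the ends of each segment, and the two sides of each cell. The map $(i,j)\mapsto(\frac{i+j-1}2,\frac{j-i-1}2)$ identifies the resulting graph with the triangular lattice of Section~\ref{sec:ingr}.

Add to the path independent Poisson \emph{marks} on each bond $\{x,x+1\}$, with intensity $\eps-V_x(\xi_t)$. We generate them by thinning an independent Poisson process of rate $2\eps$. In the joint density of the path and the marks, the exponential in \eqref{density} is replaced by a constant times the product of $\eps-V_x(\xi_t)$ over the marks.

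From now on strands are cut at the times $jT$. A strand is \emph{confined} if it stays inside one cell. Give each point $(x,jT)$ a \emph{leg tag} with probability $p_1/\ell$, and an \emph{extra tag} with probability $p_2/\ell$, all independently. A \emph{leg} is a point with a leg tag such that the strands above and below it are both confined. A confined strand is \emph{designated} if it has a leg at one of its ends, or starts at a point with an extra tag.

The \emph{trace} of a cell is the set of positions of its designated strands, as a function of time. Let $N$ be the number of these strands. A \emph{switch} is a ring on a bond whose two sites belong to the trace. The designated strands define a permutation $\pi$ from the $N$ bottom points of the trace to its $N$ top points. Changing the coins at the switches changes $\pi$. It does not change the trace, the legs, or any other strand. Let $\mathsf p$ be the law of $\pi$ when these coins are replaced by independent fair coins.

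A cell is \emph{sound} if the following conditions hold:
\begin{enumerate}[label=(\alph*)]
\item no designated strand has legs at both ends;
\item no mark lies on a bond touching the trace;
\item each of its four segments has at least $n_0$ legs, and $N$ exceeds the total number of its legs by at least $n_0$;
\item $\abs{N!\,\mathsf p(\pi')-1}\le\delta$ for every permutation $\pi'$;
\item an independent uniform variable on $[0,1]$ is less than $(1-\delta)/(N!\,\mathsf p(\pi))$.
\end{enumerate}
Cells with $\max\{\abs i,\abs j\}>25m$ are declared not sound. Let $\cG_0$ be generated by:
\begin{itemize}
\item the rings, marks, leg tags and traces, and the set of sound cells;
\item all coins, except those at the switches of sound cells;
\item the colors at all points $(x,jT)$, except at legs between two sound cells.
\end{itemize}
The extra tags are not included. The bond of a segment is frozen unless both adjoining cells are sound. The bond of a cell is frozen unless that cell is sound.

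\begin{lemma}\label{lem:binomial}
With these definitions $Z$ is a binomial height field, and $n_e\ge n_0$ on the bonds that are not frozen. For a segment, $n_e$ is its number of legs. For a cell, $n_e$ is its number of designated strands without legs. Up to replacing $k_e$ by $n_e-k_e$, the number $k_e$ counts the particles among them.
\end{lemma}

\begin{proof}
Given $\cG_0$, only the coins at the switches of the sound cells remain to be determined. They must respect (a) and produce the known colors. We show that all permutations meeting these constraints are equally likely.

The factors $\psi$ in \eqref{density}, taken at times before and after all sound cells, are known. By (b), the factors at the marks are known too. Given the strands and the leg tags, each confined strand without legs is designated independently with probability $p_2/\ell$. Under (a), the number of these strands that are designated and the number that are not do not depend on $\pi$. So the likelihood of the trace does not depend on $\pi$. Finally, summing over the coins that produce $\pi$ gives a factor $\mathsf p(\pi)$, which is cancelled by (e).

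Now fix the colors of all legs, and consider a sound cell. Let $F_0$ and $F_1$ be the numbers of particles at the bottom and top points of its trace which are not legs. Let $F_0'$ and $F_1'$ be the corresponding numbers of holes. These four numbers are known. If $a$ particles occupy the bottom legs, then $k_e=F_1-a$.

Suppose that the numbers of particles at the bottom and the top of the trace agree; otherwise there is no admissible permutation. We count the color preserving permutations satisfying (a) by first choosing the images of the bottom legs. Their number is
\[
\frac{F_0!\,F_1!}{k_e!}\cdot\frac{F_0'!\,F_1'!}{(n_e-k_e)!},
\]
which is a known constant times $\binom{n_e}{k_e}$. Summing over the colors of the legs of a segment with $k_e$ particles gives $\binom{n_e}{k_e}$ as well. Hence the particle numbers on the segments have a law proportional to the product of these binomial coefficients, subject to conservation in each cell.

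No designated strand crosses the side of a cell, so the flux through each side is known. It follows that the number of particles on the legs of a segment is a known integer plus the difference of the heights at its ends. Likewise $a$ is a known integer plus the difference of the heights at the two sides of the cell. Conversely, a finitely supported integer change of the heights, with zero increment on the frozen bonds, changes the particle numbers in a way that respects conservation. This correspondence is a bijection, and the lemma follows. (The orientation of a bond is immaterial, since $\binom nk=\binom n{n-k}$.)
\end{proof}

\subsection{Defects are sparse}\label{sec:defects}

\begin{lemma}\label{lem:defects}
The parameters can be chosen so that $n_0$ is the number given by Theorem~\ref{thm:deloc} for some $A$, and \eqref{sparse} holds with $R=3m$ for all sufficiently small $\eps$.
\end{lemma}

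\begin{proof}
Let $\delta>0$ be small, to be fixed at the end. Put $A=\delta^{-1/2}$, and take $n_0$ from Theorem~\ref{thm:deloc}. We cover the event that a given bond is defective by four events.

\emph{Geometry.} Let $\mathcal E_1$ be the event that one of the at most two cells adjoining the bond has one of the following faults:
\begin{itemize}
\item it violates (a), (c) or (d);
\item a point of the Poisson process of rate $2\eps$ lies on a bond touching its trace;
\item its uniform variable exceeds $1-2\delta$;
\item one of its confined strands has both an extra tag and a leg.
\end{itemize}
Outside $\mathcal E_1$ the bond is not frozen. This event does not involve the colors, and it is determined in a box of width at most $8\ell$ and duration at most $4T$. We estimate its probability under free stirring.

Rescale space by $\ell$ and time by $\ell^2$. Finitely many strands with distinct limiting starting points converge to independent standard Brownian motions (see \cite{DP}). Indeed, they are martingales with bounded jumps, and their mutual brackets grow only while they are adjacent, which happens for a total time $o(\ell^2)$. Independent tags remain independent when they are carried along the strands to the initial time of the box. Thus the tagged strands converge to a Poisson family of independent Brownian paths. The probability that a strand in the box carries two tags tends to zero. This disposes of (a) and of the last fault.

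In the limit, the five numbers appearing in (c) are independent Poisson variables. For each $\vartheta$ we choose $p_1,p_2$ so that they all have the same mean $\bar n$. We fix $\bar n$, independently of $\vartheta$, so that (c) fails with probability at most $\delta$. Then $N$ is Poisson with mean $5\bar n$, and we fix $N_0$ so that $N>N_0$ has probability at most $\delta$. The second fault has vanishing probability, because $\eps T\to0$.

It remains to treat (d). Given their endpoints, the limiting designated paths are independent Brownian bridges of duration $\vartheta$, conditioned to stay in an interval of length $2$. For times at least $1$, the Dirichlet heat kernel of this interval is comparable to the first term of its eigenfunction expansion. Consider successive time intervals of length $3$. It follows that in each of them, with conditional probability at least $c(N_0)$, the order of the paths after two time units is the reverse of their order after one. For $\vartheta$ large there are thus, with probability at least $1-\delta$, as many successive reversals as we wish.

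Label the points of the trace by their rank. During a reversal there is a switch between the ranks $i$ and $i+1$ for every $i<N$. Such a switch averages the current law of the permutation with its translate by the transposition $(i,i+1)$. We follow a standard argument for averaging algorithms \cite{NOOT}. If the current law has oscillation $o$, its ordered values contain a gap of size at least $o/N!$. The transpositions generate the symmetric group, so during the reversal some pair of values is averaged across this gap. The first such step lowers the squared $\ell^2$ distance to the uniform law by at least $o^2/(2N!^2)$, and no step increases it. That squared distance is at most $N!\,o^2$. Each reversal therefore multiplies it by at most $1-1/(2N!^3)$.

Hence (d) holds after a number of reversals that depends only on $N_0$ and $\delta$. We fix $\vartheta$ accordingly. For small $\eps$, the free probability of $\mathcal E_1$ is then at most $C\delta$, with $C$ an absolute constant.

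\emph{Colors.} Outside $\mathcal E_1$, the numbers $n_e$ and $k_e$ count certain strands and the particles among them. For a cell, these are its confined strands with an extra tag. For a segment, they are the strands ending at its legs. In both cases they start at the bottom of a single cell, at some time $s$. Cut this bottom into intervals $J$ of length $\gamma\ell$, where $1/\gamma$ is an integer and we take $\ell$ to be a multiple of it.

Let $\mathcal E_2$ be the event that $\abs{M_J}\le\gamma$ at time $s$ for all these $J$, and that the two counts $n,k$ satisfy $\abs{k-n/2}>A\sqrt n$. To estimate its free probability, take any sequence of such initial colorings with $\eps\to0$. Pass to a subsequence along which their empirical densities converge weakly. In the limit $n$ is Poisson with mean $\bar n$, and given $n$ the variable $k$ is binomial. Its parameter is the average of the limiting density against a fixed continuous weight, given by the probability that a Brownian path with a given starting point is counted. This parameter tends to $\frac12$ as $\gamma\to0$, uniformly in the colorings. By Chebyshev's inequality we can fix $\gamma$ so that, for small $\eps$, the free probability of $\mathcal E_2$ is at most $\delta$ for every initial coloring.

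Suppose instead that $\abs{M_J}>\gamma$ at time $s$ for some $J$. Then, for any $\gamma'\in(0,\vartheta)$, one of the following two events occurs:
\begin{itemize}
\item[$\mathcal E_3$:] for some $J$, at least $\gamma^2\ell/2$ of the strands starting in $J$ leave it during $[s,s+\gamma'\ell^2]$;
\item[$\mathcal E_4$:] for some $J$, $\abs{M_J}\ge\gamma/2$ throughout $[s,s+\gamma'\ell^2]$.
\end{itemize}
Under free stirring, the expected number of strands leaving $J$ during this time is at most $C\sqrt{\gamma'}\ell$. So $\mathcal E_3$ has free probability at most $C\sqrt{\gamma'}\gamma^{-3}$, and we fix $\gamma'$ to make this at most $\delta$.

\emph{Conclusion.} Suppose that all bonds in $\mathcal S$ are defective. Assign to each bond one of its events $\mathcal E_1,\dots,\mathcal E_4$ that occurs; there are at most $4^{\abs{\mathcal S}}$ assignments. Sort the bonds by the assigned event, by their direction, and by their coordinates $(i,j)$ modulo $10$. One class contains at least $\abs{\mathcal S}/C$ bonds, with $C$ absolute, and its boxes are arranged as in Lemma~\ref{lem:peierls}.

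For $\mathcal E_1,\mathcal E_2,\mathcal E_3$ we apply part (i) of that lemma. For $\mathcal E_4$ we apply part (ii) with $\kappa=\gamma^3\gamma'/4$, sum over the choices of the intervals $J$, and use $\eps\ell^3\to\infty$. For small $\eps$ we obtain
\[
\bP(\text{all bonds in }\mathcal S\text{ are defective})\le4^{\abs{\mathcal S}}(C\delta^{1/4})^{\abs{\mathcal S}/C},
\]
with absolute constants. A sufficiently small $\delta$ gives \eqref{sparse}. Note that the cells adjoining bonds in $B(0,12m)$ have $\abs i,\abs j\le20m$, so none of them was declared not sound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fluct}]
Let $\alpha_-$ and $\alpha_+$ be uniform on the sides $(2i-1,0)$ and $(2i-1,2m)$, respectively, for $i=1,\dots,m$. In the coordinates of $\Z^2$ these sets lie in $B(0,3m)$, at distance $\sqrt2\,m$ from each other. Moreover $\Xi=F(\xi_{2mT})-F(\xi_0)$. The proposition follows from Lemmas~\ref{lem:binomial} and~\ref{lem:defects} and Theorem~\ref{thm:deloc} with $R=3m$.
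\end{proof}

\section{Proof of ballistic propagation}\label{sec:main}

Fix $\eps\in(0,\eps_0)$, and let $\ell,T,F$ be as in Proposition~\ref{prop:fluct}. Constants may now depend on $\eps$, and in the proof of Theorem~\ref{thm:cone} also on $\lambda$ and $\varrho$.

Write $F=\sum_xf_x\cN_x$. The function $f$ has $m$ jumps, each of size $1/m$. Therefore
\[
\int\nu\,d\Sigma_F(\nu)=\tfrac12\scal{[F,[H,F]]}\le\frac1{4m},
\]
and in particular $\Sigma_F((1/m,\infty))\le\frac14$. Proposition~\ref{prop:fluct} and \eqref{FK} give $\int(1-\e^{-2mT\nu})\,d\Sigma_F\ge\frac12$. Using $1-\e^{-2mT\nu}\le2mT\nu$ on $[0,1/m]$, we conclude that
\begin{equation}\label{drude}
\int_{[0,1/m]}\nu\,d\Sigma_F(\nu)\ge\frac1{8mT}.
\end{equation}
Thus a fixed fraction of the sum rule is carried by frequencies that tend to zero with $1/m$. This is the positivity of the Drude weight.

For $t>0$ define, on real diagonal operators, the positive semidefinite symmetric form
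\[
\beta(G,G')=\int_0^ti\scal{[\tau_s(G),G']}ds=\int\frac{2(1-\cos\nu t)}\nu\,d\Sigma_{G,G'}(\nu).
\]
Since $1-\cos u\ge u^2/3$ for $\abs u\le1$, \eqref{drude} yields
\begin{equation}\label{beta}
\beta(F,F)\ge\frac{t^2}{12mT}\qquad\text{for }0<t\le m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Take $m=\lfloor L/(70\ell)\rfloor$. Conservation of the particle number gives $\sum_x\chi_{xy}=\sum_y\chi_{xy}=0$. Hence
\[
\beta(F,F)=-\frac12\int_0^t\sum_{x,y}(f_x-f_y)^2\chi_{xy}(s)\,ds .
\]
Moreover $\sum_x(f_{x+r}-f_x)^2\le r^2/m$. Taking expectations and using \eqref{beta}, we obtain \eqref{transport} with $c=1/(12T)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:window}]
Let $g$ be a real even Schwartz function whose Fourier transform $\hat g$ takes values in $[0,1]$, equals $1$ near $0$, and vanishes outside $[-E,E]$. Put $\widetilde\cN_y=\int g(u)\tau_u(\cN_y)\,du$. Then $\widetilde\cN_y\psi=\hat g(H-E_0)\cN_y\psi$ lies in the range of $P_E$.

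Replace $\chi_{xy}(s)$ by $\widetilde\chi_{xy}(s)=i\langle[\tau_s(\cN_x),\widetilde\cN_y]\rangle$. This inserts the factor $\hat g(\nu)$ in the integral defining $\beta$. By \eqref{drude}, the bound \eqref{transport} remains valid for $\widetilde\chi$ when $L$ is large.

Take $L=\lceil Ct\rceil$ and suppose that \eqref{EKbound} holds. If $\abs{x-y}\ge\kappa t^{1/3}$ and $s\le t$, choose $O_s$ with $r=\abs{x-y}/2$. Then
\[
\E\abs{\widetilde\chi_{xy}(s)}\le C\,\E\norm{P_E(\tau_s(\cN_x)-O_s)P_E}+\E\big\lVert[O_s,\widetilde\cN_y]\big\rVert .
\]
Both terms decay faster than any power of $t$. For the second this follows from the Lieb--Robinson bound and the decay of $g$. Since $\widetilde\chi$ is bounded, the distances below $\kappa t^{1/3}$ contribute at most $C\kappa^3t^2$ to the left side of \eqref{transport}. For small $\kappa$ and large $t$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
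Let $m=\lceil t\rceil$ and $\mathcal X=\{(2i-1)\ell:1\le i\le m\}$. Add to $H$ the term $\mu\sum_x\cN_x$, with $\mu$ uniform on $[0,\frac12\eps^{3/2}]$ and independent of $\omega$. This changes the ground state but not $\tau_s(\cN_x)$, and the fields still satisfy $\abs{a_x}\le\eps^{3/2}$. In this proof $\E$ includes the average over $\mu$. For almost every $\mu$ the ground state is unique.

\emph{Step 1: the compressibility.} For an interval $I$ let $\cN_I=\sum_{x\in I}\cN_x$ and
\[
\kappa_I=2\int_{\nu>0}\nu^{-1}\,d\Sigma_{\cN_I}(\nu),\qquad\text{so that}\qquad\beta(\cN_I,\cN_I)\le2\kappa_I .
\]
Add a further term $s\cN_I$ to the Hamiltonian, and write $E_0(\mu,s)$ and $\kappa_I(\mu,s)$ for the resulting quantities. The function $E_0$ is concave. By second order perturbation theory, $-\partial_s^2E_0=\kappa_I$ wherever the ground state is unique. Hence, for $a>0$,
\[
a\int_{-a}^a\kappa_I(\mu,s)\,ds\le2E_0(\mu,0)-E_0(\mu,2a)-E_0(\mu,-2a).
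\]
Cut the two bonds at the ends of $I$. Up to a bounded error, the right side becomes $2e(\mu)-e(\mu+2a)-e(\mu-2a)$, where $e(\mu)$ is the ground state energy of $I$ alone. The function $e$ is concave, with derivative in $[0,\abs I]$. So the integral of this second difference over $\mu\in\R$ is at most $4a^2\abs I$. For every $\omega$, the average of $\kappa_I(\mu,s)$ over $\mu$ and over $s\in[-a,a]$ is therefore at most
\begin{equation}\label{compress}
C(\abs I+a^{-2}).
\end{equation}

We use the randomness to remove the average over $s$. Let $\mathcal R$ be the event
\[
\sum_{0\le x\le3m\ell}d(\omega_x)^{-2}\le C_2t ,
\]
with $C_2$ so large that $\mathcal R$ has probability at least $\frac12$. Let $I\subset[0,3m\ell]$ and $\abs s\le s_0=\frac12(C_2t)^{-1/2}$. On $\mathcal R$ we have $d(\omega_x)\ge2s_0$ for $x\in I$. By regularity, the joint density $\boldsymbol\varrho$ of the fields then satisfies
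\[
\boldsymbol\varrho(\omega+s\mathbf 1_I)\,\boldsymbol\varrho(\omega-s\mathbf 1_I)\ge c\,\boldsymbol\varrho(\omega)^2 ,
\]
and hence $\boldsymbol\varrho(\omega)\le C\big(\boldsymbol\varrho(\omega+s\mathbf 1_I)+\boldsymbol\varrho(\omega-s\mathbf 1_I)\big)$. Average over $s$, change variables, and apply \eqref{compress} with $a=\lambda s_0$. We obtain
\begin{equation}\label{kappa}
\E\,\mathbf 1_{\mathcal R}\,\beta(\cN_I,\cN_I)\le Ct .
\end{equation}

\emph{Step 2: the velocity.} Let $v\in(0,1)$ and $r=\lceil vt\rceil$, and let $K_*$ be the left side of \eqref{informal}. Write $\beta_{xy}=\beta(Q_x,Q_y)$. If $y-x\ge r$, conservation of the particle number gives
\[
[\tau_s(Q_x),Q_y]=-\sum_{x'\le x}\ \sum_{y'>y}[\tau_s(\cN_{x'}),\cN_{y'}].
\]
By the Lieb--Robinson bound, the pairs with $y'-x'>Ct$ contribute at most $C\e^{-ct}$ for $s\le t$. At most $Ct^2$ pairs remain, so
\begin{equation}\label{far}
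\E\abs{\beta_{xy}}\le Ct^3K_*+C\e^{-ct}\qquad\text{for }\abs{x-y}\ge r .
\end{equation}

For $x\in\mathcal X$ and $I=(x,x+r]$ we have $\cN_I=Q_{x+r}-Q_x$. Positivity of $\beta$ gives
\[
\beta_{xx}\le\beta(\cN_I,\cN_I)+2\abs{\beta_{x,x+r}},\qquad\abs{\beta_{xy}}\le\tfrac12(\beta_{xx}+\beta_{yy}).
\]
By \eqref{beta}, for every $\omega$ and $\mu$,
\[
\frac{mt^2}{12T}\le\sum_{x,y\in\mathcal X}\beta_{xy}\le2r\sum_{x\in\mathcal X}\beta_{xx}+\sum_{\substack{x,y\in\mathcal X\\ \abs{x-y}\ge r}}\abs{\beta_{xy}} .
\]
Multiply by $\mathbf 1_{\mathcal R}$, take expectations, use \eqref{kappa} and \eqref{far}, and divide by $m$. The result is
\[
\frac{t^2}{24T}\le Crt+Ct^4K_*+Ct\e^{-ct},
\]
with constants independent of $v$. Choosing $v$ small, we conclude that $K_*\ge ct^{-2}$ for all large $t$.
\end{proof}

\section{Proof of the strong disorder bound}\label{sec:strong}

We use the following case of \cite[Theorem~1]{DGHP}. There are $\gamma_0,c_0,c_0'>0$ with this property. Let $\gamma<\gamma_0$, and consider on $n$ sites the Hamiltonian
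\[
\sum_x\theta_x\sigma_x^z+(\gamma/2)^2\sum_xW_x .
\]
Here the $\theta_x$ are independent and uniform on $[0,1]$, and $W_x$ is self-adjoint, supported on $\{x,x+1\}$, with $\norm{W_x}\le1$. Then, with probability at least $\exp(-\gamma^{c_0'}n)$, there is a unitary $U$ which diagonalizes this Hamiltonian in the canonical basis and is quasi-local in the following sense. For every $O$ supported on an interval, $U^*OU=\sum_{j\ge0}O_j$, where $O_j$ is supported within distance $j$ of that interval and $\norm{O_j}\le\gamma^{c_0j}\norm O$.

The deduction of Proposition~\ref{prop:strong} is the usual argument with rare insulating regions \cite{DGHP,NR}.

\begin{proof}[Proof of Proposition~\ref{prop:strong}]
A regular density dominates a multiple of the uniform density on $[\frac14,\frac34]$. Hence each $\omega_x$ can be sampled, with a fixed positive probability, as $\frac14+\frac12\theta_x$. Subtracting $\frac\lambda4\sum_x\cN_x$ from $H$ does not change $\tau_t(\cN_x)$.

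If all fields in an interval $I$ of length $n$ are sampled in this way, the restriction of $H$ to $I$ is, up to a constant, a multiple of a Hamiltonian of the above form with $\gamma=C\lambda^{-1/2}$. For large $\lambda$, the interval therefore admits a unitary $U$ as above with probability at least $\e^{-C_3n}$, where $C_3$ does not depend on $\lambda$.

Suppose that such an interval lies strictly between $x$ and $y$. Conjugate $H$ by $U$. The part of $H$ inside $I$ becomes diagonal, so each of its conjugated local terms may be replaced by its diagonal part. Truncate the expansions of these terms, and of the two bonds connecting $I$ to its complement, at $j=n/10$. The error in norm is at most $C_\lambda n\gamma^{c_0n/10}$.

What remains is a sum $H_-+H_+$. Here $H_-$ consists of everything to the left of $I$, the left connecting bond, and the diagonal terms that meet the left half of $I$. The operator $H_+$ consists of the rest. For large $n$, both act diagonally on the sites where their supports overlap, so they commute. The observables $\cN_x$ and $\cN_y$ commute with $U$, and their evolutions under $H_-+H_+$ commute with the other observable. Duhamel's formula gives
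\[
\norm{[\tau_t(\cN_x),\cN_y]}\le C_\lambda\abs t\,n\gamma^{c_0n/10}.
\]

Let $r=\abs{x-y}$ be large and $n=\lfloor(\ln r)/(2C_3)\rfloor$. For $\lambda$ large, the last bound is at most $C_\lambda\abs t\,r^{-8}$. There are at least $r/(2n)$ disjoint intervals of length $n$ between $x$ and $y$. Independently, each is of the required kind with probability at least $r^{-1/2}$. The probability that none of them is of this kind is at most $\exp(-\sqrt r/(2n))\le Cr^{-8}$. This proves the proposition for large $r$, and for bounded $r$ it is trivial.
\end{proof}

\end{document}
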